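\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\calS}{\mathcal S}
\newcommand{\calP}{\mathcal P}
\newcommand{\calB}{\mathcal B}
\newcommand{\om}{\Omega}
\newcommand{\pr}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert #1 \right\Vert}
\newcommand{\pair}[1]{\langle #1 \rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title{Continuity of the gradient and integrability of the vorticity
for weak solutions of the Navier-Stokes equations up to the boundary}
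\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider weak solutions of the three dimensional Navier-Stokes
equations in a smooth bounded domain with the no-slip condition. We
prove that the velocity gradient is continuous up to the boundary
wherever the velocity is locally bounded, whatever singularities the
solution has elsewhere. The corresponding statement for local
solutions is known to be false. It follows that the
Caffarelli-Kohn-Nirenberg theorem and the boundary regularity criteria
hold at the level of the gradient. We also prove that the vorticity of
every weak solution is continuous in time with values in $L^1$ of the
whole domain, with a bound linear in the total dissipation. This
extends Constantin's estimate to a no-slip boundary. Neither theorem
requires an energy inequality.
\end{abstract}

\section{Introduction}
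Let $\om\subset\R^3$ be a bounded domain with smooth boundary. This
paper concerns the behaviour at $\pr\om$ of the velocity gradient of
{\it weak solutions} of the initial boundary value problem
\begin{equation}\label{nse}
\left\{
\begin{array}{cl}
u_t-\Delta u+(u\cdot\nb)u+\nb p=f,\quad \dv u=0
&\mbox{ in }Q_T=\om\times(0,T),\\
u=0&\mbox{ on }\pr\om\times(0,T),\\
u(\cdot,0)=u_0&\mbox{ in }\om .
\end{array}
\right.
\end{equation}
A weak solution is any solution in the energy class (see Definition
\ref{def:weak}). We impose no energy inequality, global or local. For
$z=(x,t)\in\overline\om\times(0,T]$ put
\[
B_{x,r}=\{y:|y-x|<r\},\qquad
Q^+_{z,r}=\big(B_{x,r}\times(t-r^2,t)\big)\cap Q_T .
\]
We call $z$ {\it regular} if $u$ is bounded in $Q^+_{z,r}$ for some
$r>0$, and we write $\calS$ for the set of the remaining points.

Much is known about which points are regular. Caffarelli, Kohn and
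Nirenberg \cite{CKN} showed that the interior part of $\calS$ has zero
one dimensional parabolic Hausdorff measure $\calP^1$ if $u$ is a
suitable weak solution. Seregin \cite{S02} proved this at a flat
boundary, and Seregin, Shilkin and Solonnikov \cite{SSS} at a curved
one. Rougher boundaries are studied in \cite{Br,Wa}. Gustafson, Kang
and Tsai \cite{GKT} proved that a point $z$ of a flat boundary is
regular for a suitable weak solution if
\begin{equation}\label{gkt}
\limsup_{r\to0_+}r^{1-\frac3m-\frac2n}
\norm{u}_{L^n_tL^m_x(Q^+_{z,r})}\le\e ,
\end{equation}
where $1\le 3/m+2/n\le2$, $2<n\le\infty$ and $(m,n)\ne(3/2,\infty)$.
Singular points do occur in the interior for suitable smooth forces,
by the recent construction \cite{OAI}; see also \cite{LR}.

Much less is known about the solution {\it at} a regular boundary
point. Near an interior regular point all spatial derivatives of $u$
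are bounded when $f$ is smooth \cite{Se}. At the boundary, the results
just quoted give only H\"older continuity of $u$, and no local argument
can give a bounded gradient. Kang \cite{K05} constructed a bounded
Stokes flow which vanishes on part of a flat boundary and has an
unbounded normal derivative there. Seregin and \v Sver\'ak \cite{SS}
found a shear flow with the same property, which also solves the
Navier-Stokes equations. Further examples, including Navier-Stokes
flows of finite energy, are due to Chang and Kang \cite{CK1,CK2} and to
Kang, Lai, Lai and Tsai \cite{KLLT1}.

Each of these flows is driven by something rough in time: an imposed
pressure gradient, a flux through a distant part of the boundary, or a
distant force. The pressure transmits the roughness instantly. In
problem \eqref{nse} with smooth data the same role could be played by a
singularity of the solution itself, and the available estimates do not
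exclude this. The pressure is known to have time integrability of every
order less than $2$ \cite{SW,GS}, whereas the local theory of the
Stokes system \cite{S00} needs an order greater than $2$ in order to
bound $\nb u$. Thus it remained possible that one singular point makes
the vorticity blow up on a whole open piece of the boundary. Our first
theorem shows that this never happens.

\begin{thm}[Continuity of the gradient]\label{TH1}
Let $f\in L^6(Q_T)$ and let $u$ be a weak solution of \eqref{nse}.
Let $x_0\in\overline\om$, $r>0$ and $0\le t_1<t_2\le T$, and suppose
that $u$ is bounded in $(\om\cap B_{x_0,r})\times(t_1,t_2)$. Then
$\nb u$ is continuous on
\[
(\overline\om\cap B_{x_0,r})\times(t_1,t_2].
\]
\end{thm}

{\bf Comments for Theorem \ref{TH1}}:
\begin{enumerate}
\item Nothing is assumed about the pressure, or about $u$ outside the
cylinder beyond its being a weak solution. In particular $u$ may have
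other singular points on $\pr\om$. This is the difficult case.

\item Every criterion for boundedness becomes a criterion for
continuity of $\nb u$. This applies to \eqref{gkt} and to the local
Prodi-Serrin conditions at the boundary \cite{K04}. For suitable weak
solutions with $f=0$, the set where $\nb u$ is not locally bounded is
$\calP^1$-null up to the boundary. See Corollary \ref{cor:ckn}.

\item By the examples above, the no-slip condition is needed on all of
$\pr\om$. The structure of the nonlinear term is needed as well. The
energy bound puts $(u\cdot\nb)u$ in $L^2_tL^1_x$, but a distant force
which is $L^2$ in time and smooth in space can already produce an
unbounded gradient (Remark \ref{rem:example}).

\item The theorem does not reduce the size of $\calS$. Nor do we claim
that $\nb u$ is H\"older continuous. The modulus of continuity given by
the proof depends on that of $t\mapsto\int_0^t\int_\om|\nb u|^2$.
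\end{enumerate}

The main tool is a short time expansion of the Stokes semigroup $S(t)$
away from the diagonal. Let $d$ be the distance to the boundary, $K$
the kernel of the Helmholtz projection, and
$\Gamma(a,t)=(\pi t)^{-1/2}e^{-a^2/4t}$. If $g$ vanishes near $x$, then
up to an error that is smaller by a power of $t$,
\[
\nb S(t)g(x)\approx\Big\{\int_\om
\big[\Gamma(d(x),t)-\Gamma(d(x)+d(y),t)\big]K(x,y)g(y)\,dy\Big\}
\otimes\nb d(x)
\]
(see Lemma \ref{lem:expansion}). Each of the two terms can be as large
as $t^{-1/2}$, which just fails to be square integrable. For
$g=\dv(u\otimes u)$, however, they can be estimated in two different
ways. In the first term we integrate by parts and use the kinetic
energy. In the second we use $\Gamma\le C/d(y)$ and Hardy's inequality,
which bounds $\int|u||\nb u|/d$ by the dissipation. Boundary layer
correctors and this use of Hardy's inequality are familiar from Kato's
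work on the inviscid limit \cite{Kato}. Pointwise bounds for the Green
tensor of the half space are found in \cite{Sol,KLLT2}. Here we need
the leading term itself, and in a curved domain.

The same balance gives a global a priori estimate. In the absence of
boundaries, Constantin \cite{Co} showed that the vorticity
$\omega=\curl u$ remains bounded in $L^1$; see also \cite{Li}. His
argument integrates the equation for $|\omega|$. At a no-slip wall this
leaves the uncontrolled flux $\int_{\pr\om}\pr_n|\omega|$, and to our
knowledge the estimate has not been available for \eqref{nse}. For
bounds of a different kind on time averages of the boundary vorticity,
see Vasseur and Yang \cite{VY}. We write $V$ for the space of
solenoidal fields in $W^{1,2}_0(\om)$.

\begin{thm}[Integrability of the vorticity]\label{TH2}
Let $u_0\in V$, $f\in L^2(Q_T)$ and $\curl f\in L^1(Q_T)$. Then every
weak solution of \eqref{nse} satisfies
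$\omega\in C([0,T];L^1(\om))$, and
\begin{equation}\label{L1}
\begin{split}
\sup_{0\le t\le T}\int_\om|\omega(x,t)|\,dx\le C\Big(
&\norm{\nb u_0}_{L^2(\om)}+\norm{f}_{L^2(Q_T)}\\
&+\norm{\curl f}_{L^1(Q_T)}+\int_{Q_T}|\nb u|^2\Big),
\end{split}
\end{equation}
where $C$ depends only on $\om$.
\end{thm}

Thus the vorticity stays strongly continuous in $L^1(\om)$ through
singular times, and none of it concentrates on the wall. Data in $L^2$
are covered in Remark \ref{rem:data}.

The paper is arranged as follows. Section 2 fixes the notation, recalls
the linear results we use, and proves a localized gradient estimate for
the Stokes semigroup. Section 3 contains the expansion and the proof of
Theorem \ref{TH1}. Theorem \ref{TH2} is proved in Section 4. The
Appendix justifies the interior inequality for $|\omega|$ for arbitrary
weak solutions.

\section{Preliminaries}

This section collects notation and known facts, and then proves two
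lemmas on the localization of the Stokes operator.

We write $\norm{\cdot}_m$ for the norm of $L^m(\om)$ and
$\pair{g,h}=\int_\om g\cdot h$, without complex conjugation. For
matrices, $(a\otimes b)_{ij}=a_ib_j$, $(\nb u)_{ij}=\pr_ju_i$ and
$(\dv F)_i=\pr_jF_{ij}$. We fix a function
$d\in C^\infty(\overline\om)$ which is positive in $\om$ and equals
$\dist(\cdot,\pr\om)$ near $\pr\om$. The letter $C$ denotes constants
which may depend on $\om$ and on the Lebesgue exponents. Any other
dependence is indicated.

Let $\PP$ be the Helmholtz projection, $L^m_\sigma=\PP L^m(\om)$, and
let $A=-\PP\Delta$ be the Stokes operator with the no-slip condition.
Set
\[
R_\lambda=(\lambda+A)^{-1}\PP,\qquad S(t)=e^{-tA}\PP,\qquad
\Sigma=\{\lambda\ne0:|\arg\lambda|\le3\pi/4\}.
\]
For $\lambda\in\Sigma$ we always put $k=|\lambda|^{1/2}$. Then
$\operatorname{Re}\sqrt\lambda\ge k/3$. Let $\gamma_t$ be the upward
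oriented contour made of the rays $\arg\lambda=\pm3\pi/4$,
$|\lambda|\ge1/t$, and of the arc $|\lambda|=1/t$ in $\Sigma$. We have
\begin{equation}\label{contour}
S(t)=\frac1{2\pi i}\int_{\gamma_t}e^{\lambda t}R_\lambda\,d\lambda,
\qquad
\int_{\gamma_t}|e^{\lambda t}|\,k^{-\alpha}\,|d\lambda|
\le C_\alpha t^{\frac\alpha2-1}.
\end{equation}

We use Hardy's inequality and the Gagliardo-Nirenberg inequality:
\begin{gather}
\norm{v/d}_2\le C\norm{\nb v}_2\qquad(v\in W^{1,2}_0),\label{hardy}\\
\norm{h}_\infty\le C\norm{h}_{18}^{5/6}\norm{h}_{W^{1,18}}^{1/6}.
\label{GN}
\end{gather}
The exponent $18$ is just a convenient large number. From \eqref{GN}
and interpolation, for $w\in W^{2,18}\cap W^{1,18}_0$ and $k>0$,
\begin{equation}\label{GN2}
\norm{\nb w}_\infty\le
Ck^{-5/6}\big(k^2\norm{w}_{18}+\norm{\nb^2w}_{18}\big).
\end{equation}

\begin{defi}\label{def:weak}
Let $u_0\in L^2_\sigma$ and $f\in L^2(Q_T)$. A {\bf weak solution} of
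\eqref{nse} is a function
$u\in L^\infty(0,T;L^2_\sigma)\cap L^2(0,T;V)$ which is weakly
continuous in $L^2$ on $[0,T]$, has $u(0)=u_0$, and satisfies
\[
\frac{d}{dt}\pair{u,\varphi}+\pair{\nb u,\nb\varphi}
=\pair{f-(u\cdot\nb)u,\varphi}\qquad\mbox{for all }\varphi\in V
\]
in the sense of distributions on $(0,T)$.
\end{defi}

\begin{rem}
For a weak solution $(u\cdot\nb)u\in L^1(0,T;L^{3/2})$. Testing with
the eigenfunctions of $A$ shows that, for all $0\le\tau\le t\le T$,
\begin{equation}\label{duhamel}
u(t)=S(t-\tau)u(\tau)+\int_\tau^tS(t-s)\big(f-(u\cdot\nb)u\big)(s)\,ds .
\end{equation}
\end{rem}

The following results are known. Throughout, $1<m<\infty$ and
$\lambda\in\Sigma$.

\begin{itemize}
\item[(a)] {\it Resolvent estimates} \cite{Gi,FS}. For $g\in L^m$, the
field $w=R_\lambda g$ is the unique solution in
$W^{2,m}\cap W^{1,m}_0$ of $\lambda w-\Delta w+\nb q=g$, $\dv w=0$, and
\begin{equation}\label{res}
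k^2\norm{w}_m+k\norm{\nb w}_m+\norm{\nb^2w}_m+\norm{\nb q}_m
\le C\norm{g}_m .
\end{equation}
Consequently, for $m\le n\le\infty$ and $t>0$,
\begin{equation}\label{semi}
\norm{\nb S(t)g}_n\le
Ct^{-\frac12-\frac32(\frac1m-\frac1n)}\norm{g}_m ,
\end{equation}
and $t\mapsto S(t)$ is norm continuous from $(0,\infty)$ into the
bounded operators $L^m\to C^1(\overline\om)$.

\item[(b)] {\it The gradient estimate in $L^\infty$} of Abe, Giga and
Hieber \cite{AGH}. If $\PP g\in L^\infty$ and $k\ge k_0>0$, then
\begin{equation}\label{agh}
\norm{\nb R_\lambda g}_\infty\le C(k_0)\,k^{-1}\norm{\PP g}_\infty .
\end{equation}
This is proved there for large $k$. For bounded $k$ it follows from
\eqref{res}.

\item[(c)] {\it The Helmholtz projection.} By the regularity theory of
the Neumann problem, $\PP$ is bounded on $W^{j,m}(\om)$ for every
$j\ge0$, and
\begin{equation}\label{kernel}
\PP g(x)=\int_\om K(x,y)g(y)\,dy\qquad(x\notin\supp g).
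\end{equation}
Here $K=-\nb_x\nb_yN$ and $N$ is the Neumann function of $\om$. The
kernel $K$ is smooth on $\overline\om\times\overline\om$ off the
diagonal.

\item[(d)] {\it The Bogovskii operator} \cite[Section III.3]{Ga}. There
is a linear operator $\calB$ on functions of mean zero with
$\dv\calB\phi=\phi$, which is bounded from $W^{j,m}_0$ to
$W^{j+1,m}_0$ for $j=0,1$ and all $m$. Together with Sobolev's
inequality this gives, for $\phi\in W^{1,m}_0$ of mean zero, $m>3/2$
and $1/m_*=1/m+1/3$,
\begin{equation}\label{bog}
\norm{\calB\phi}_m\le C\norm{\phi}_{m_*},\quad
\norm{\nb\calB\phi}_m\le C\norm{\phi}_m,\quad
\norm{\nb^2\calB\phi}_m\le C\norm{\nb\phi}_m .
\end{equation}
\end{itemize}

The first lemma says that, away from the support of $g$, the field
$R_\lambda g$ is essentially the resolvent applied to a H\"older
continuous force. The estimates are scaling invariant. Once a point
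$x_0\in\overline\om$ is fixed, we write $\om_\rho=\om\cap B_{x_0,\rho}$.

\begin{lemm}\label{lem:local}
There is $\kappa=\kappa(\om)\ge2$ with the following property. Let
$1<l\le2$, $x_0\in\overline\om$, $0<\rho\le\diam\om$, and let
$\lambda\in\Sigma$ with $k\rho\ge1$. Suppose that $g\in L^l$ vanishes
in $\om_{\kappa\rho}$, and put $M=\rho^{-3/l}\norm{g}_l$. Then there
are $h\in W^{1,18}(\om)$, $h'\in L^{18}(\om)$ and
$b\in W^{2,18}_0(\om)$ such that
\begin{equation}\label{split}
R_\lambda g=R_\lambda h+R_\lambda h'+b\qquad\mbox{in }\om_\rho,
\end{equation}
\begin{equation}\label{split1}
\norm{h}_{18}+\rho\norm{\nb h}_{18}+k^2\rho\norm{\nb b}_{18}
+k\rho\big(\norm{h'}_{18}+\norm{\nb^2b}_{18}\big)\le C\rho^{1/6}M .
\end{equation}
Moreover,
\begin{equation}\label{split2}
\norm{\PP h}_\infty\le CM,\qquad
\norm{\nb R_\lambda h'}_\infty+\norm{\nb b}_\infty
\le Ck^{-1}(k\rho)^{-5/6}M .
\end{equation}
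\end{lemm}

\begin{proof}
Let $w=R_\lambda g$, let $q$ be its pressure, and set
\[
N_m(s)=s^{-3/m}\big\Vert\,k^2|w|+k|\nb w|+|\nb^2w|+|\nb q|\,
\big\Vert_{L^m(\om_s)} .
\]
By \eqref{res}, $N_l(\kappa\rho)\le CM$. Since $\om$ is smooth, there
is $\kappa_0=\kappa_0(\om)\ge1$ for which the local Poincar\'e
inequality
\[
\norm{q-c}_{L^m(\om_s)}\le Cs\norm{\nb q}_{L^m(\om_{\kappa_0s})}
\]
holds with a suitable constant $c$. We take $\kappa=(3\kappa_0)^4$.

Let $\rho\le s\le\kappa\rho/(3\kappa_0)$ and suppose that
$N:=N_m(3\kappa_0s)$ is finite. Let $n$ satisfy $3/2<n<\infty$ and
$0\le1/m-1/n\le1/3$. The inequalities of Poincar\'e and Sobolev,
together with $ks\ge1$, give a constant $c$ such that
\begin{equation}\label{sob}
\big\Vert\,|q-c|+|\nb w|+k|w|\,\big\Vert_{L^n(\om_{2s})}
\le Cs^{1+3/n}N .
\end{equation}
Take $\chi\in C^\infty_0(B_{x_0,2s})$ with $\chi=1$ on $B_{x_0,s}$ and
$|\nb^j\chi|\le Cs^{-j}$. The function $w\cdot\nb\chi=\dv(\chi w)$ has
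mean zero and belongs to $W^{1,n}_0$. Define
\[
b=\calB(w\cdot\nb\chi),\qquad h=(q-c)\nb\chi-\lambda b,\qquad
h'=\Delta b-2(\nb\chi\cdot\nb)w-w\Delta\chi .
\]
Since $\chi g=0$, the solenoidal field $\chi w-b$ solves the resolvent
problem with pressure $\chi(q-c)$ and right side $h+h'$. Hence
\begin{equation}\label{cut}
\chi w-b=R_\lambda(h+h').
\end{equation}
As $n_*\le m$, the first inequality in \eqref{bog} and H\"older's
inequality give
\[
k^2\norm{b}_n\le Ck^2s^{-1}\norm{w}_{L^{n_*}(\om_{2s})}\le Cs^{3/n}N .
\]
By \eqref{sob} and the third inequality in \eqref{bog}, the norms
$\norm{\nb^2b}_n$, $\norm{h}_n$ and $\norm{h'}_n$ obey the same bound.
So does $k\norm{\nb b}_n$, by interpolation. Applying \eqref{res} in
$L^n$ to \eqref{cut}, we find
\[
N_n(s)\le CN_m(3\kappa_0s).
\]
Three such steps lead from $l$ to $18$. The first has
$1/n=1/l-1/3<2/3$, and the other two have equal increments. Thus
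$N_{18}(3\kappa_0\rho)\le CM$.

We carry out the construction once more with $s=\rho$ and $m=n=18$.
Then \eqref{cut} gives \eqref{split}, and the bound for
$\norm{h}_{18}$ has just been proved. We now have
\[
k^2\norm{w}_{L^{18}(\om_{2\rho})}+k\norm{\nb w}_{L^{18}(\om_{2\rho})}
+\norm{\nb q}_{L^{18}(\om_{2\rho})}\le C\rho^{1/6}M .
\]
The other bounds in \eqref{split1} follow from this, \eqref{sob},
\eqref{bog} and the definitions of $b,h,h'$. Finally, \eqref{split2}
follows from \eqref{split1}: apply \eqref{GN} to $\PP h$ and to
$\nb b$, and apply \eqref{GN2} and \eqref{res} to $R_\lambda h'$.
\end{proof}

The next estimate will be used in Section 4. It is essential there that
the power of $t$ is exactly $-1/2$.

\begin{lemm}\label{lem:off}
Let $1<l\le2$, $g\in L^l$, $x\in\overline\om$ and
$\delta=\dist(x,\supp g)$. Then for all $t>0$,
\begin{equation}\label{off}
|\nb S(t)g(x)|\le Ct^{-1/2}\big(\delta+\sqrt t\,\big)^{-3/l}\norm{g}_l .
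\end{equation}
\end{lemm}

\begin{proof}
If $\delta\le\kappa\sqrt t$, this follows from \eqref{semi}. Otherwise
take $x_0=x$ and $\rho=\delta/\kappa$. On $\gamma_t$ we have
$k\rho\ge1$, and hence $k\ge1/\diam\om$. By \eqref{split},
\eqref{split2} and \eqref{agh},
\[
|\nb R_\lambda g|\le Ck^{-1}\delta^{-3/l}\norm{g}_l
\qquad\mbox{in }\om_\rho .
\]
Now use \eqref{contour}.
\end{proof}

\section{Boundary regularity of the gradient}

In this section we prove Theorem \ref{TH1}. We begin by finding the
boundary layer of the resolvent for smooth data. Put
\[
E(x)=e^{-\sqrt\lambda\,d(x)},\qquad\mbox{so that }\ |E|\le e^{-kd/3}.
\]

\begin{lemm}\label{lem:layer}
Let $\lambda\in\Sigma$, $k\ge1$ and $2\le m<\infty$. Then
\begin{align}
\norm{\lambda R_\lambda\varphi-(1-E)\PP\varphi}_m
&\le Ck^{-1/3}\norm{\varphi}_{W^{3,18}},\label{layer1}\\
\big\Vert\nb R_\lambda h-\lambda^{-1/2}E\,\PP h\otimes\nb d\big\Vert_\infty
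&\le Ck^{-1-1/21}\norm{h}_{W^{1,18}} .\label{layer2}
\end{align}
\end{lemm}

\begin{proof}
Let $\norm{\varphi}_{W^{3,18}}=1$ and $\psi=\PP\varphi$. Then
$\norm{\psi}_{C^2(\overline\om)}\le C$. Since $\psi$ is tangent to the
boundary, $|\psi\cdot\nb d|\le Cd$. Put
\[
v=\lambda^{-1}(1-E)\psi,\qquad
\phi=\dv v=\lambda^{-1/2}E\,\psi\cdot\nb d .
\]
Both $v$ and $\phi$ vanish on $\pr\om$, so $\phi$ has mean zero. Also
$|\phi|\le Ck^{-2}e^{-kd/4}$ and $|\nb\phi|\le Ck^{-1}$. Therefore
$\norm{\phi}_{m_*}\le Ck^{-2-1/3}$, and by \eqref{bog} the field
$b=\calB\phi$ satisfies
\begin{equation}\label{bsmall}
k^2\norm{b}_m+\norm{\nb^2b}_m\le Ck^{-1/3}.
\end{equation}
Because $|\nb d|=1$ near $\pr\om$, we have
\[
(\lambda-\Delta)E=\big(\lambda(1-|\nb d|^2)+\sqrt\lambda\,\Delta d\big)E=O(k),
\]
and so $(\lambda-\Delta)v=\psi+O(k^{-1})$ uniformly in $\om$. Hence
$v-b=R_\lambda(\psi+e)$ with $\norm{e}_m\le Ck^{-1/3}$, that is,
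\[
R_\lambda\varphi=v-b-R_\lambda e .
\]
With \eqref{res} and \eqref{bsmall} this proves \eqref{layer1}.

Now take $m=18$. By \eqref{GN2}, the gradients of $b$ and $R_\lambda e$
are bounded by $Ck^{-7/6}$. Since
$\nb v=\lambda^{-1/2}E\,\psi\otimes\nb d+O(k^{-2})$, we obtain
\begin{equation}\label{layer3}
\big\Vert\nb R_\lambda\varphi
-\lambda^{-1/2}E\,\PP\varphi\otimes\nb d\big\Vert_\infty
\le Ck^{-7/6}\norm{\varphi}_{W^{3,18}} .
\end{equation}
Finally let $\norm{h}_{W^{1,18}}=1$. Extending $h$ to $\R^3$ and
mollifying at scale $\e\le1$, we get $\varphi$ with
\[
\norm{h-\varphi}_{18}\le C\e,\qquad
\norm{h-\varphi}_{W^{1,18}}\le C,\qquad
\norm{\varphi}_{W^{3,18}}\le C\e^{-2}.
\]
By \eqref{GN}, $\norm{\PP(h-\varphi)}_\infty\le C\e^{5/6}$. We apply
\eqref{agh} to $h-\varphi$ and \eqref{layer3} to $\varphi$. The left
side of \eqref{layer2} is then at most
$Ck^{-1}(\e^{5/6}+k^{-1/6}\e^{-2})$. With $\e=k^{-1/17}$ this is
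$Ck^{-1-5/102}\le Ck^{-1-1/21}$.
\end{proof}

We come to the expansion announced in the introduction. There are two
boundary layers, one at the source and one at the point of observation.
Estimate \eqref{layer1} handles the first by duality, and
\eqref{layer2} handles the second. From now on
\[
\sigma=\frac1{60},\qquad
\Gamma(a,t)=\frac1{\sqrt{\pi t}}\,e^{-a^2/4t}.
\]

\begin{lemm}\label{lem:expansion}
Let $1<l\le2$, $0<\delta\le\diam\om$ and
$t_\delta=\min\{1,(\delta/\kappa)^2\}$. Suppose that
$x\in\overline\om$ and that $g\in L^l$ vanishes in
$\om\cap B_{x,\delta}$. Then for $0<t\le t_\delta$,
\begin{equation}\label{expansion}
\begin{split}
\nb S(t)g(x)=\Big\{\int_\om
\big[\Gamma(d(x),t)-\Gamma(d(x)+d(y),t)\big]
K(x,y)g(y)\,dy\Big\}&\otimes\nb d(x)\\
&+\mathcal R,
\end{split}
\end{equation}
where $|\mathcal R|\le Ct^{-1/2+\sigma}\norm{g}_l$ and
$C=C(\om,l,\delta)$.
\end{lemm}

It is important that the gain $\sigma$ does not depend on $l$.

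\begin{proof}
Let $\norm{g}_l=1$ and $\lambda\in\gamma_t$. Constants may depend on
$\delta$. With $x_0=x$ and $\rho=\delta/\kappa$ we have $k\ge1$ and
$k\rho\ge1$, so Lemma \ref{lem:local} applies. It gives $h,h',b$ with
\begin{equation}\label{hb}
\norm{h}_{W^{1,18}}+\norm{\lambda b}_{W^{1,18}}+k\norm{h'}_{18}\le C .
\end{equation}
By \eqref{split}, \eqref{split2} and \eqref{layer2},
\begin{equation}\label{step1}
\nb R_\lambda g(x)=\lambda^{-1/2}E(x)\,\PP h(x)\otimes\nb d(x)
+O(k^{-1-1/21}).
\end{equation}

We next identify $\PP h$. Set $W=\PP[(1-E)g]$. By \eqref{kernel}, $W$
has a bounded Lipschitz norm on $\om_\rho$. Let
$\varphi\in C^\infty_0(\om_\rho)$ with $\norm{\varphi}_{W^{3,18}}=1$.
We compute $\pair{\lambda R_\lambda g,\varphi}$ in two ways, using the
symmetry of $R_\lambda$ and $\PP$. First, \eqref{layer1} with
$m=l/(l-1)$ gives
\[
\pair{\lambda R_\lambda g,\varphi}=\pair{g,\lambda R_\lambda\varphi}
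=\pair{W,\varphi}+O(k^{-1/3}).
\]
Second, by \eqref{split}, \eqref{hb}, \eqref{layer1} and
$\norm{E}_1\le Ck^{-1}$,
\[
\pair{\lambda R_\lambda g,\varphi}
=\pair{h+h',\lambda R_\lambda\varphi}+\pair{\lambda b,\varphi}
=\pair{\PP h+\lambda b,\varphi}+O(k^{-1/3}).
\]
So the field $\Theta=\PP h+\lambda b-W$ satisfies
\[
|\pair{\Theta,\varphi}|\le Ck^{-1/3}\norm{\varphi}_{W^{3,18}}
\qquad\mbox{for all }\varphi\in C^\infty_0(\om_\rho).
\]
By \eqref{hb} and Morrey's inequality, $\Theta$ is also bounded in
$C^{5/6}(\overline{\om_\rho})$. For $0<\e\le\rho$, the set $\om_\e$
contains a ball of radius comparable to $\e$. We test each component of
$\Theta$ against a standard bump function of integral one supported in
this ball, and obtain
\[
|\Theta(x)|\le C\big(\e^{5/6}+k^{-1/3}\e^{-6}\big).
\]
The choice $\e=\rho k^{-1/21}$ gives $|\Theta(x)|\le Ck^{-1/30}$.
Moreover $b=0$ on $\pr\om$, so
\[
|E\,\lambda b|\le Ce^{-kd/3}d^{5/6}\le Ck^{-5/6}.
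\]
Therefore $E(x)\PP h(x)=E(x)W(x)+O(k^{-1/30})$. Inserting this in
\eqref{step1} and using \eqref{kernel}, we arrive at
\[
\begin{split}
\nb R_\lambda g(x)=\Big\{\int_\om
\frac{e^{-\sqrt\lambda\,d(x)}-e^{-\sqrt\lambda\,(d(x)+d(y))}}{\sqrt\lambda}
\,K(x,y)g(y)\,dy\Big\}&\otimes\nb d(x)\\
&+O(k^{-1-2\sigma}).
\end{split}
\]
For $a\ge0$ the Laplace transform of $\Gamma(a,\cdot)$ is
$\lambda^{-1/2}e^{-a\sqrt\lambda}$. Integration over $\gamma_t$ and
\eqref{contour} now give \eqref{expansion}.
\end{proof}

For a force in divergence form, the critical power $t^{-1/2}$ falls
only on the $L^1$ norm of the stress.

\begin{lemm}\label{lem:stress}
Let $l,\delta,x,t$ be as in Lemma \ref{lem:expansion}. If the matrix
field $F\in W^{1,l}_0(\om)$ vanishes in $\om\cap B_{x,\delta}$, then
\begin{equation}\label{stress}
|\nb S(t)\dv F(x)|\le C\Big(t^{-1/2}\norm{F}_1
+\Big\Vert\frac{\dv F}{d}\Big\Vert_1
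+t^{-1/2+\sigma}\norm{\dv F}_l\Big),
\end{equation}
where $C=C(\om,l,\delta)$.
\end{lemm}

\begin{proof}
Apply \eqref{expansion} to $g=\dv F$. The kernels $K(x,y)$ and
$\nb_yK(x,y)$ are bounded for $|x-y|\ge\delta$. The factor
$\Gamma(d(x),t)\le t^{-1/2}$ does not depend on $y$, and an integration
by parts gives
\[
\Big|\int_\om K(x,y)\dv F(y)\,dy\Big|\le C\norm{F}_1 .
\]
For the other term, $\sup_{t>0}\Gamma(a,t)\le C/a$ yields
$\Gamma(d(x)+d(y),t)\le C/d(y)$.
\end{proof}

We can now prove the first theorem.

\begin{proof}[Proof of Theorem \ref{TH1}]
Let $0<\rho<r$ and $t_1<\tau<t_2$, and put
$U=\overline\om\cap\overline{B_{x_0,\rho}}$. Choose
$\chi\in C^\infty_0(B_{x_0,r})$ equal to one on the
$\delta$-neighbourhood of $\overline{B_{x_0,\rho}}$, for some small
$\delta>0$. Set
\[
F=(\chi-1)\,u\otimes u,\qquad
g_1=f-\dv(\chi\,u\otimes u),\qquad g_2=\dv F .
\]
By \eqref{duhamel}, for $\tau\le t\le t_2$,
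\begin{equation}\label{decomp}
u(t)=S(t-\tau)u(\tau)+v_1(t)+v_2(t),\qquad
v_j(t)=\int_\tau^tS(t-s)g_j(s)\,ds .
\end{equation}
The first term is continuous in $C^1(\overline\om)$ for $t>\tau$. For
$\eta>0$ define
\[
v_j^\eta(t)=\int_\tau^{\max\{\tau,\,t-\eta\}}S(t-s)g_j(s)\,ds .
\]
Since $g_j\in L^1(\tau,t_2;L^{3/2})$, we have
$v_j^\eta\in C([\tau,t_2];C^1(\overline\om))$.

\medskip
{\it Step 1: the distant part.} We show that $\nb v_2$ is continuous on
$U\times[\tau,t_2]$. This step does not use the boundedness of $u$. Let
\[
\mathcal A=\sup_{0\le t\le T}\norm{u(t)}_2,\qquad
D(\eta)=\sup_{0\le t\le T}\int_{(t-\eta)_+}^t\norm{\nb u(s)}_2^2\,ds .
\]
Then $D(\eta)\to0$ as $\eta\to0$, because $\nb u\in L^2(Q_T)$. Choose
$l\in(1,2)$ by $3(1-1/l)=\sigma$, and $n$ by $1/n=1/l-1/2$. Then
$\norm{u}_n\le C\norm{u}_2^{1-\sigma}\norm{\nb u}_2^\sigma$. We have
$|g_2|\le C(|u||\nb u|+|u|^2)$, with $C$ depending on $\chi$. Hence
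H\"older's inequality and \eqref{hardy} give, for almost every time,
\[
\norm{F}_1\le C\mathcal A^2,\qquad
\norm{g_2/d}_1\le C\norm{\nb u}_2^2,\qquad
\norm{g_2}_l\le C\mathcal A^{1-\sigma}\norm{\nb u}_2^{1+\sigma}.
\]
Also $F\in W^{1,l}_0$ for almost every time. By H\"older's inequality
in time,
\[
\int_{(t-\eta)_+}^t(t-s)^{-\frac12+\sigma}
\norm{\nb u(s)}_2^{1+\sigma}ds
\le C\eta^{\frac\sigma2}D(\eta)^{\frac{1+\sigma}2}.
\]
We apply Lemma \ref{lem:stress} at each point of $U$ and integrate in
time. For $\eta\le t_\delta$ this gives
\begin{equation}\label{key}
\sup_{U\times[\tau,t_2]}|\nb(v_2-v_2^\eta)|
\le C\Big(\eta^{\frac12}\mathcal A^2+D(\eta)
+\eta^{\frac\sigma2}\mathcal A^{1-\sigma}D(\eta)^{\frac{1+\sigma}2}\Big).
\end{equation}
The right side tends to zero with $\eta$. So $\nb v_2$ is a uniform
limit of continuous functions on $U\times[\tau,t_2]$.

\medskip
{\it Step 2: the near part.} Let $P(m)$ be the statement that $\nb u$
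belongs to $L^m$ on every compact subset of
$(\overline\om\cap B_{x_0,r})\times(t_1,t_2]$. We know $P(2)$. Assume
$P(m)$ for some $m\in\{2,3,6\}$, and define $m'$ by $1/m'=1/m-1/6$.
Since $u$ is bounded on $(\om\cap\supp\chi)\times(\tau,t_2)$ and
$f\in L^6$, we have $g_1\in L^m(\om\times(\tau,t_2))$. By \eqref{semi},
\[
\norm{\nb v_1(t)}_{m'}\le C\int_\tau^t(t-s)^{-3/4}\norm{g_1(s)}_m\,ds .
\]
The kernel $t^{-3/4}$ belongs to $L^{6/5}(0,T)$, so Young's inequality
gives $\nb v_1\in L^{m'}(\om\times(\tau,t_2))$. As $\rho$ and $\tau$
are arbitrary, \eqref{decomp} and Step 1 give $P(m')$. Thus $P(2)$
implies $P(3)$, and $P(3)$ implies $P(6)$.

Finally, with $m=6$ the same estimate gives
\[
\sup_{\om\times[\tau,t_2]}|\nb(v_1-v_1^\eta)|
\le C\eta^{1/12}\norm{g_1}_{L^6(\om\times(\tau,t_2))} .
\]
Hence $\nb v_1$ is continuous on $\overline\om\times[\tau,t_2]$. By
\eqref{decomp} and Step 1, $\nb u$ is continuous on
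$U\times(\tau,t_2]$. Letting $\rho\uparrow r$ and $\tau\downarrow t_1$
finishes the proof.
\end{proof}

Let $\calS_1$ be the set of points $z\in\overline\om\times(0,T]$ such
that $\nb u$ is unbounded in $Q^+_{z,r}$ for every $r>0$.

\begin{cor}\label{cor:ckn}
Let $f\in L^6(Q_T)$ and let $u$ be a weak solution of \eqref{nse}. Then
$\calS_1=\calS$, and for every $z\notin\calS$ the gradient $\nb u$ is
continuous on the closure of $Q^+_{z,r}$ for some $r>0$. In particular:
\begin{itemize}
\item[(a)] If $f=0$ and $u$ is suitable in the interior and near the
boundary, in the sense of \cite{CKN,SSS}, then $\calP^1(\calS_1)=0$.
\item[(b)] If $u$ is suitable near a flat part of $\pr\om$ in the sense
of \cite{GKT}, and \eqref{gkt} holds at a point $z$ of that part with
the constant $\e$ of \cite[Theorem 1.1]{GKT}, then $\nb u$ is
continuous on the closure of some $Q^+_{z,r}$.
\end{itemize}
\end{cor}

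\begin{proof}
If $\nb u$ is bounded in $Q^+_{z,r}$, then $u$ is bounded in a smaller
cylinder, because $u\in L^\infty(0,T;L^2)$. Thus $\calS\subset\calS_1$.
Theorem \ref{TH1} gives the converse inclusion and the continuity. In
(a) we have $\calP^1(\calS)=0$ by \cite{CKN,SSS}. In (b) we have
$z\notin\calS$ by \cite{GKT}.
\end{proof}

\begin{rem}\label{rem:example}
The following linear example, in the spirit of \cite{CK2}, shows that
Step 1 is a borderline estimate. Let $x_0\in\pr\om$, and choose
$\varphi\in C^\infty_0(\om)$ with $\PP\varphi(x_0)\ne0$. By
\eqref{layer2} and \eqref{contour}, for $t\le1$,
\[
\nb S(t)\varphi(x_0)
=(\pi t)^{-1/2}\,\PP\varphi(x_0)\otimes\nb d(x_0)+O(t^{-1/2+\sigma}).
\]
Let $t_0=1/2$ and $\beta(s)=(t_0-s)^{-1/2}|\log(t_0-s)|^{-1}$, so that
$\beta\in L^2(0,t_0)$. The Stokes flow
$v(t)=\int_0^t\beta(s)S(t-s)\varphi\,ds$ is bounded, vanishes on all of
$\pr\om$, and has zero force near $\pr\om$. Nevertheless
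$|\nb v(x_0,t)|\to\infty$ as $t\uparrow t_0$.
\end{rem}

\section{Integrability of the vorticity}

In this section we prove Theorem \ref{TH2}. The idea is never to
integrate the equation for $|\omega|$ up to the wall. We use it
separately in each layer $d\approx R$, over a time interval of length
$R^2$. The cutoff errors are then time averages of $\omega$, and these
can be estimated by the linear theory.

Let $\{Q\}$ be a Whitney decomposition of $\om$ into cubes. Let $r_Q$
and $y_Q$ be the side and the centre of $Q$, and let $Q^*$ be the
concentric cube of side $3r_Q/2$. We have $d\approx r_Q$ on $Q^*$. For
a vector field $g$ define
\[
[g]=\sum_Qr_Q^{-1/2}\norm{g}_{L^{6/5}(Q)} .
\]

\begin{lemm}\label{lem:strip}
For $v\in W^{1,2}_0(\om)$,
\begin{equation}\label{atoms}
[(v\cdot\nb)v]\le C\norm{\nb v}_2^2 .
\end{equation}
If $[g]<\infty$, then for all $R>0$ and $t>0$,
\begin{equation}\label{strip}
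\int_{\{d<R\}}|\nb S(t)g|\,dx\le C\frac{R}{\sqrt t}\,[g].
\end{equation}
\end{lemm}

\begin{proof}
By H\"older's and Sobolev's inequalities on $Q$,
\[
\begin{split}
r_Q^{-1/2}\norm{(v\cdot\nb)v}_{L^{6/5}(Q)}
&\le r_Q^{-1/2}\norm{v}_{L^3(Q)}\norm{\nb v}_{L^2(Q)}\\
&\le C\int_Q\Big(|\nb v|^2+\frac{|v|^2}{d^2}\Big).
\end{split}
\]
Summing over $Q$ and using \eqref{hardy}, we get \eqref{atoms}.

For \eqref{strip} it is enough to consider $g$ supported in one cube
$Q$, since $\sum_Qg1_Q$ converges in $L^{6/5}$. Write $r=r_Q$. The set
$\{d<R\}$ meets $Q^*$ only if $r\le CR$. In that case \eqref{semi} and
H\"older's inequality give
\[
\int_{Q^*}|\nb S(t)g|\le Cr^{1/2}t^{-1/2}\norm{g}_{6/5}
\le CRt^{-1/2}r^{-1/2}\norm{g}_{6/5}.
\]
For $x\notin Q^*$, Lemma \ref{lem:off} with $l=6/5$ gives
\[
|\nb S(t)g(x)|\le Ct^{-1/2}|x-y_Q|^{-5/2}\norm{g}_{6/5}.
\]
Since $\pr\om$ is smooth, the measure of $\{d<R\}\cap B_{y_Q,L}$ is at
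most $CRL^2$ for all $L>0$. Summing over the annuli
$|x-y_Q|\approx2^jr$, $j\ge0$, we find
\[
\int_{\{d<R\}\setminus Q^*}|x-y_Q|^{-5/2}dx\le CRr^{-1/2}.
\]
This proves \eqref{strip}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TH2}]
By \eqref{duhamel} we have $u=a+v$, where
\[
a(t)=S(t)u_0+\int_0^tS(t-s)f(s)\,ds,\qquad
v(t)=-\int_0^tS(t-s)\big((u\cdot\nb)u\big)(s)\,ds .
\]
Testing the equation for $a$ with $Aa$ gives
\[
\sup_{0\le t\le T}\norm{\nb a(t)}_2\le
M_0:=\norm{\nb u_0}_2+\norm{f}_{L^2(Q_T)} .
\]
Put $e(s)=\norm{\nb u(s)}_2^2$. By Lemma \ref{lem:strip} and the bound
$|\{d<2R\}|\le CR$, for all $R>0$ and almost every $\tau$,
\begin{equation}\label{strip2}
\int_{\{d<2R\}}|\nb u(\tau)|\le CR^{1/2}M_0
+CR\int_0^\tau\frac{e(s)}{\sqrt{\tau-s}}\,ds .
\end{equation}
Fix $t\in(0,T]$. For $0<s<t$,
\[
\int_{\max\{s,\,t-R^2\}}^t\frac{d\tau}{\sqrt{\tau-s}}
\le2\min\Big\{\sqrt{t-s},\,\frac{R^2}{\sqrt{t-s}}\Big\}.
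\]
Hence the time average
\[
J_R=\frac1{R^2}\int_{(t-R^2)_+}^t\int_{\{d<2R\}}|\omega|\,dx\,d\tau
\]
satisfies
\[
J_R\le CR^{1/2}M_0+C\int_0^t
\min\Big\{\frac{\sqrt{t-s}}R,\,\frac R{\sqrt{t-s}}\Big\}\,e(s)\,ds .
\]
From now on $R$ runs over the powers $2^j$, $j\in\mathbb Z$. For each
$s$ the minima form two geometric series in $R$. So for every
$\delta>0$,
\begin{equation}\label{sumJ}
\sum_{R\le\delta}J_R\le C\delta^{1/2}M_0
+C\int_0^t\min\Big\{1,\,\frac\delta{\sqrt{t-s}}\Big\}\,e(s)\,ds .
\end{equation}

Choose $0\le\theta\in C^\infty_0((1/2,2))$ with
$\sum_R\theta(\xi/R)=1$ for all $\xi>0$. Choose
$0\le\vartheta\in C^\infty([0,\infty))$ with $\vartheta\le1$,
$\vartheta(0)=1$ and $\vartheta=0$ on $[1,\infty)$. Let
$0<\delta\le\delta_0:=2\max d$. For $R\le\delta$ we apply Lemma
\ref{lem:kato} of the Appendix with
\[
\zeta(x,\tau)=\theta\big(d(x)/R\big)\,\vartheta\big((t-\tau)/R^2\big).
\]
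We have $|\pr_\tau\zeta|+|\Delta\zeta|\le CR^{-2}$ and
$|\nb\zeta|\le C/d$. Writing
\[
G=|\nb u|^2+\frac{|u|^2}{d^2}+|\curl f|,
\]
we obtain
\[
\int_\om|\omega(t)|\,\theta(d/R)\le\int_\om|\omega(0)|\,\theta(d/R)
+CJ_R+C\int_0^t\int_{\{R/2<d<2R\}}G .
\]
The layers in the last term have bounded overlap, and $G\in L^1(Q_T)$
by \eqref{hardy}. We sum over $R\le\delta$ and use \eqref{sumJ}:
\begin{equation}\label{tight}
\begin{split}
\int_{\{d\le\delta/2\}}|\omega(t)|\le{}&\int_{\{d<2\delta\}}|\omega(0)|
+C\delta^{1/2}M_0+C\int_0^T\int_{\{d<2\delta\}}G\\
&+C\int_0^t\min\Big\{1,\,\frac\delta{\sqrt{t-s}}\Big\}\,e(s)\,ds .
\end{split}
\end{equation}
The choice $\delta=\delta_0$ gives \eqref{L1}.

It remains to prove continuity. Splitting at $s=t-\delta$, we see that
the last integral in \eqref{tight} is at most
\[
\delta^{1/2}\int_0^Te(s)\,ds
+\sup_{0\le t'\le T}\int_{(t'-\delta)_+}^{t'}e(s)\,ds .
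\]
So the right side of \eqref{tight} tends to zero as $\delta\to0$,
uniformly in $t$. By Lemma \ref{lem:kato},
$\omega\in C([0,T];L^1(\{d\ge\delta/2\}))$ for each $\delta>0$. These
two facts give $\omega\in C([0,T];L^1(\om))$.
\end{proof}

\begin{rem}\label{rem:data}
Suppose only that $u_0\in L^2_\sigma$. Then $u(s)\in V$ for almost
every $s$, and we can apply Theorem \ref{TH2} from such a time on.
Hence $\omega\in C((0,T];L^1(\om))$. If $f=0$ and $u$ satisfies the
energy inequality, each interval $(0,t)$ contains a time $s$ with
$\norm{\nb u(s)}_2^2\le\norm{u_0}_2^2/t$. Therefore
\[
\int_\om|\omega(x,t)|\,dx\le
C\big(t^{-1/2}\norm{u_0}_2+\norm{u_0}_2^2\big)
\qquad\mbox{for all }t>0 .
\]
\end{rem}

\begin{rem}
If $u$ solves the unforced equations with viscosity $\nu$, then
$\nu^{-1}u(x,t/\nu)$ solves \eqref{nse}, and the terms of \eqref{L1}
all scale in the same way. Thus for $f=0$ the estimate \eqref{L1} holds
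for every viscosity with the same constant, as it does without
boundaries.
\end{rem}

\section{Appendix}

Here we prove the interior inequality used in Section 4. For smooth
solutions it is a localized form of Constantin's computation \cite{Co}.
It holds for all weak solutions because of the commutator lemma of
DiPerna and Lions.

\begin{lemm}\label{lem:kato}
Under the assumptions of Theorem \ref{TH2},
$\omega\in C([0,T];L^1(\om'))$ for every compact $\om'\subset\om$. For
every $t\in[0,T]$ and every smooth $\zeta\ge0$ with compact support in
$\om\times[0,t]$,
\[
\begin{split}
\int_\om|\omega(t)|\,\zeta(t)\le\int_\om|\omega(0)|\,\zeta(0)
&+\int_0^t\!\int_\om|\omega|\,
(\pr_\tau\zeta+\Delta\zeta+u\cdot\nb\zeta)\\
&+\int_0^t\!\int_\om\big(|\omega||\nb u|+|\curl f|\big)\,\zeta .
\end{split}
\]
\end{lemm}

\begin{proof}
Testing the equation with curls of compactly supported fields, we get
\[
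\pr_t\omega-\Delta\omega+\dv(\omega\otimes u)
=H:=(\omega\cdot\nb)u+\curl f\in L^1(Q_T)
\]
in the sense of distributions. Let $\omega_\e$ be the mollification of
$\omega$ in $x$. On compact subsets of $\om$, and for small $\e$, it is
smooth in $x$ and absolutely continuous in $t$, and
\[
\pr_t\omega_\e-\Delta\omega_\e+(u\cdot\nb)\omega_\e=H_\e,
\]
where $H_\e$ is the mollification of $H$ plus a commutator. Since
$u\in L^2(0,T;W^{1,2})$ and $\omega\in L^2(Q_T)$, the commutator tends
to zero in $L^1(0,T;L^1_{\rm loc}(\om))$ by \cite[Lemma II.1]{DL}. So
$H_\e\to H$ in that space.

Suppose that $Y$ is smooth in $x$, absolutely continuous in $t$, and
solves $(\pr_t-\Delta+u\cdot\nb)Y=Z$. By convexity,
\[
(\pr_t-\Delta+u\cdot\nb)\big(|Y|^2+\eta^2\big)^{1/2}\le|Z|
\qquad\mbox{for }\eta>0 .
\]
We multiply by $\zeta$, integrate using $\dv u=0$, and let $\eta\to0$:
\begin{equation}\label{kato}
\int_\om|Y(t)|\,\zeta(t)\le\int_\om|Y(0)|\,\zeta(0)
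+\int_0^t\!\int_\om\Big(|Y|\,(\pr_\tau\zeta+\Delta\zeta+u\cdot\nb\zeta)
+|Z|\,\zeta\Big).
\end{equation}
First take $Y=\omega_\e-\omega_{\e'}$ and $\zeta$ independent of time.
The right side of \eqref{kato} tends to zero uniformly in $t$ as
$\e,\e'\to0$, because $\omega(0)\in L^2(\om)$ and
$\omega,u\in L^2(Q_T)$. Thus $\omega_\e$ is a Cauchy family in
$C([0,T];L^1(\om'))$. At each time its limit is the distribution
$\curl u(t)$, and this proves the first assertion. For the second, take
$Y=\omega_\e$ in \eqref{kato} and let $\e\to0$.
\end{proof}

\end{document}
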